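\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.7cm,vmargin=2.5cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\half}{\mathbb{H}}
\newcommand{\disc}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\LP}{\de_{\mathrm{LP}}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\hm}{hm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

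\begin{document}

\title[A polynomial rate for the loops of FK Ising model]
{A polynomial rate of convergence for the loop ensemble of FK Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the loops of the critical FK Ising model converge to
CLE$(16/3)$ at a polynomial rate. After a conformal map to the unit disc,
the L\'evy--Prokhorov distance between the two ensembles is at most
$CR^{-\alpha}$, where $R$ is the conformal radius of the domain in lattice
units. The bound holds for the boundary touching loops and for the full
nested ensemble, with loops compared in the uniform distance. The constants
are the same for all simply connected domains. The result covers the square
lattice, isoradial graphs with bounded angles, and all critical doubly
periodic planar Ising models.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The setup informally}

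The \emph{FK Ising model} is the random cluster model with cluster weight
$2$. A planar configuration is encoded by the loops that separate its open
clusters from its dual clusters. At criticality there are loops at every
scale, nested inside one another.

Kemppainen and Smirnov identified their scaling limit on the square lattice,
first for the loops that touch the boundary \cite{KS1} and then for all loops
\cite{KS2}. The limit is the conformal loop ensemble CLE$(16/3)$ of Sheffield
\cite{Sh}. Both proofs pass through subsequential limits and give no bound on
the error. In this article we show that the error is at most a power of the
mesh, however rough the boundary is.

\subsection{The main result}

We use lattices of unit mesh and large domains. The lattices are the
\emph{$c_0$-regular} s-embeddings of Section~\ref{ssec:lattices}. They include
the square lattice, isoradial graphs whose rhombus angles are bounded away
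from $0$ and $\pi$, and the canonical embedding of any critical doubly
periodic planar Ising model. An \emph{admissible domain} is a bounded simply
connected lattice domain with wired boundary.

Let $\Theta$ be the collection of all loops in such a domain, and
$\Theta_\partial$ the collection of those that touch the boundary. Let $\CLE$
be the nested CLE$(16/3)$ in the unit disc $\disc$, and $\CLE_\partial$ its
boundary touching loops. Loops are compared in the uniform distance up to
reparametrization, and collections of loops in the induced Hausdorff distance.
We write $\LP$ for the corresponding L\'evy--Prokhorov distance between laws.

\begin{theorem}\label{thm:main}
For each $c_0>0$ there exist $\alpha>0$ and $C<\infty$ with the following
property. Let $\Omega$ be an admissible domain on a $c_0$-regular lattice, let
$\phi:\Omega\to\disc$ be conformal and onto, and put $R=|(\phi^{-1})'(0)|$.
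Then
\[
\LP\big(\phi(\Theta),\CLE\big)\le CR^{-\alpha}
\qquad\text{and}\qquad
\LP\big(\phi(\Theta_\partial),\CLE_\partial\big)\le CR^{-\alpha}.
\]
\end{theorem}

For approximations of a fixed domain with mesh $1/N$, the radius $R$ is of
order $N$ and the rate is $N^{-\alpha}$.

\begin{remark}
A power of $R$ is the best possible form of the first bound. Approximate a
slit disc of radius $R$ on the square lattice. The image of a face next to the
tip of the slit contains a ball of radius $cR^{-1/2}$ that no loop enters,
while the loops of $\CLE$ are dense. Hence $\alpha\le1/2$. We do not determine
the optimal exponent, and the one given by the proof is small.
\end{remark}

The main difficulty is the number of curves. To find all loops of diameter at
least $s$ we need about $\log(1/s)$ generations of explorations, each run in
the fractal domains left by the previous one. If each generation turned an
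error $\eps$ into $\eps^c$, the final rate would only be logarithmic.

We arrange for the errors to add up instead. We couple two discrete models and
follow a grid of marked points in each. After every generation we move the
points of the second model slightly, so that the remaining domains are again
\emph{exactly} conformally equivalent. This works as long as points in the same
domain stay within hyperbolic distance $O(\log(1/s))$, which is the purpose of
Lemma~\ref{lem:neck}. The loops are then recovered from the distances between
neighbouring marked points.

\subsection{Previous results on scaling limits and rates of convergence}

The fermionic observable is due to Smirnov \cite{Sm}. It was extended to
isoradial graphs by Chelkak and Smirnov \cite{CS} and to s-embeddings by
Chelkak \cite{Ch}. Besides \cite{KS1,KS2}, the convergence of FK Ising loops
and of their exploration is treated by Benoist and Hongler \cite{BH} and by
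Garban and Wu \cite{GW}. Chelkak and Wei \cite{CW} recently extended the
crossing estimates of \cite{CDH} to s-embeddings, and pointed out that
convergence to CLE on such graphs can be derived from them. Convergence to CLE
for other cluster weights is the subject of the recent preprints
\cite{ADHLM,OA}, which we do not use.

Polynomial rates are known for single curves. They were obtained for
loop-erased random walk by Bene\v{s}, Johansson Viklund and Kozdron \cite{BJK}
and by Johansson Viklund \cite{JV}, and in a general framework by Binder and
Richards \cite{BR}. A rate for the FK Ising observable, and its consequence for
one interface, are discussed in \cite{Ch}. We know of no earlier rate for the
FK Ising loop ensemble.

Several ideas below are borrowed. The exploration branch comes from
\cite{Sh,KS1}, and the iteration inside complementary components from
\cite{CN,BH}. The Skorokhod embedding is used as in \cite{LSW,BJK}. The
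splitting of a branch into excursions and dust follows \cite{GW}. The treatment
of the observable near the boundary follows \cite{Ch}.

\subsection{Organization of the article}

Section~\ref{sec:setup} contains the definitions.
Section~\ref{sec:regularity} derives a priori bounds from crossing estimates.
Section~\ref{sec:observable} uses the observable to approximate the driving
process of one curve. Section~\ref{sec:coupling} couples one generation of the
exploration in two models, and Section~\ref{sec:proof} proves
Theorem~\ref{thm:main}.

\section{The setup and the exploration}\label{sec:setup}

\subsection{Lattices}\label{ssec:lattices}

An \emph{s-embedding} \cite{Ch} is a tiling of the plane by tangential
quadrilaterals whose vertices are alternately black and white. The black
diagonals form a planar graph. It carries the FK Ising model with edge
parameters $p=2\tan\frac\theta2/(1+\tan\frac\theta2)$. Here $\tan^2\theta$ is
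the product of the sines of the two black half-angles of the tile, divided by
the same product for the white ones.

There is a function $\cQ$ that increases along each side, from its white end to
its black end, by the length of the side. It extends to a Lipschitz function on
$\C$. We call the tiling \emph{$c_0$-regular} if the side lengths lie in
$[c_0,c_0^{-1}]$, the half-angles are at least $c_0$, and
\begin{equation}\label{eq:flat}
|\cQ(z)-\cQ(w)|\le c_0^{-1}|z-w|^{1-c_0}\qquad\text{for }|z-w|\ge1 .
\end{equation}
In the examples of the introduction $\cQ$ is bounded, see \cite[Section~1]{Ch}.

Join the incentre of each tile to the midpoints of its sides. This draws the
\emph{medial graph}, and from now on vertices, edges and faces are those of
this graph. It is $4$-regular, and its faces are coloured like a chessboard. We
orient each edge so that the black face is on its left. A configuration gives
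each vertex a \emph{state}, black or white, which tells which two opposite
faces are joined there. The edges are linked in pairs so as not to separate
the joined faces. This produces the loops.

\subsection{Domains}

A \emph{domain} is a bounded simply connected open set whose boundary is a
union of edges. Slits are allowed, and boundary points are prime ends. A
boundary edge takes the colour of the adjacent face of the domain. A vertex on
the boundary is a \emph{corner}. It is adjacent to between one and four sectors
of the domain, and the colour changes exactly when this number is even. At a
corner with three sectors the two inner edges are always linked. A loop
\emph{touches the boundary} if it passes through a corner.

A domain is \emph{monochromatic} if its boundary has one colour, and
\emph{admissible} if this colour is black. In a \emph{Dobrushin domain} the
counterclockwise arc from a corner $a$ to a corner $b$ is white, the other arc
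is black, and $b$ has two sectors. Its edges form loops and one
\emph{interface} from $a$ to $b$. Black arcs are wired and white arcs are free.
The weight of a configuration is then a product of local factors and of
$\sqrt2$ per loop.

Cut a Dobrushin domain along the first edge of its interface. By counting
sectors we see that the result is a Dobrushin domain with the same $b$,
possibly together with a monochromatic domain. If the edge ends at $b$, the
result is two monochromatic domains. Similarly, cut a monochromatic domain
along the inner edge that leaves a three-sector corner $b$. The rest of the
loop through $b$ becomes the interface of a Dobrushin domain. In all cases the
weights factorize, so the components carry conditionally independent FK Ising
models.

\subsection{Branches and generations}

Let $D$ be a black domain and let $a\ne\xi$ be boundary points, with $\xi$ not a
vertex. The \emph{branch} from $a$ to $\xi$ is defined as follows.
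\begin{enumerate}
\item Slide counterclockwise along the boundary to the first corner $b$ with
three sectors. Stop if $\xi$ is reached first.
\item Follow the loop through $b$ until it closes or hits the boundary between
$b$ and $\xi$.
\item The component with $\xi$ on its boundary is now black. Return to (1) in
this component, starting from the current point.
\end{enumerate}
In a white domain we exchange the colours and reflect. This preserves the class
of lattices, so it is enough to treat branches in black domains.

By a \emph{curve} we mean a branch or an interface. The \emph{target} of an
interface is $\xi=b$. Let $D_t$ be the component of $D\setminus\gamma[0,t]$ with
$\xi$ on its boundary. The \emph{right arc} of $D_t$ runs counterclockwise from
the tip $\gamma(t)$ to $\xi$, and the other arc is the \emph{left arc}. The
components of the complement of the whole curve are its \emph{pockets}.

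The pockets of an interface are monochromatic. A branch also leaves one
Dobrushin pocket for each loop that it abandons, and the interface of that
pocket completes the loop. A \emph{generation} consists of a branch followed by
all these interfaces. It reveals complete loops and leaves monochromatic
domains.

\subsection{Conventions}

The constants $c,C,\beta,\eta>0$ depend only on $c_0$ and may change from line
to line. A parameter is \emph{small} if it is below such a constant.

Let $\rad(D,z)$ be the conformal radius and $\de_D$ the hyperbolic distance of
curvature $-1$. An object is \emph{seen from $z$} after the component of $z$ is
mapped conformally onto $\disc$ with $z\mapsto0$. We use the Koebe and Beurling
estimates freely. In particular,
\begin{equation}\label{eq:koebe}
\rad(D,w)\ge e^{-2\de_D(z,w)}\rad(D,z),\qquad
\de_D(z,w)\ge\tfrac12\log\Big(1+\frac{|z-w|}{\dist(z,\partial D)}\Big).
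\end{equation}
Also, a connected set of diameter $\ell$ has diameter at most
$C(\ell/\rad(D,z))^{1/2}$ when seen from $z$. For this reason single edges are
negligible at all the scales that we consider.

Given a conformal map $\psi:D\to\half$ with $\psi(a)=0$ and $\psi(\xi)=\infty$,
we parametrize a curve by half-plane capacity. Let $g_t:D_t\to\half$ be $\psi$
followed by the Loewner map, and let $U_t$ be the driving function. For a
branch, $[U_t,V_t]$ is the image of the white arc, with $V_t=U_t$ when there is
none. Sliding takes no time and causes negligible jumps. For an interface we
put $V_t=\infty$. In both cases $X_t=V_t-U_t$.

\section{Regularity of loops and pockets}\label{sec:regularity}

\subsection{Crossing estimates}

\begin{theorem}[{\cite[Corollary~1.3]{CW}}; see {\cite{CDH}} for $\Z^2$]
\label{thm:rsw}
For each $M$ there is $\eta(M)>0$ with the following property. If two opposite
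sides of a discrete topological rectangle are at extremal distance at most $M$,
then an open path joins them with probability at least $\eta(M)$, under any
boundary conditions. The same holds for dual paths.
\end{theorem}

Suppose that some edges have been explored, and let $\mathcal K$ be their union
with the boundary. A \emph{black bridge} is a crosscut of the complement of
$\mathcal K$ that ends at vertices, runs in black faces, and passes from one
face to the next only through vertices in the black state. White bridges are
defined in the same way.

Let $Q$ be a topological rectangle, disjoint from $\mathcal K$, with two
opposite sides on $\mathcal K$ at extremal distance $M$. Suppose that its
conformal radius at its centre is large, depending on $M$. Then all faces are
small in the conformal coordinates of $Q$, and the middle half of $Q$ is
approximated by a discrete rectangle of comparable extremal length.
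Theorem~\ref{thm:rsw} gives the following.
\begin{quote}
Given the exploration and the states outside $Q$, a bridge of a prescribed
colour crosses $Q$ with probability at least $\eta(M)$.
\end{quote}
The lower bounds on conformal radii in our statements make this applicable,
through \eqref{eq:koebe}. For disjoint rectangles we condition successively.

A loop cannot cross a bridge at an interior point. Inspecting the corners gives
the following \emph{crossing rule}. A curve can cross a black bridge only at an
endpoint on the right arc, and a white bridge only at an endpoint on the left
arc. It crosses at each endpoint at most once. The rule has two consequences in
half-plane coordinates with the tip at $0$.

\smallskip\noindent\emph{Confinement.} Suppose that the target lies in
$B(0,y)$. Both ends of a half-annulus around $B(0,y)$ lie on the same arc, so a
bridge of the appropriate colour in it cannot be crossed. Thus the curve stays
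in $B(0,2y)$ with probability at least $\eta$. It leaves $B(0,y')$ with
probability at most $C(y/y')^\beta$.

\smallskip\noindent\emph{Sweeping.} Suppose that the target lies outside
$B(0,3y)$. With probability at least $\eta$ there is a black bridge in
$\{y<|\zeta|<2y\}$ and a white one in $\{2y<|\zeta|<3y\}$. Then, before leaving
$B(0,3y)$, the curve runs from the positive to the negative half-axis between
these bridges. So it meets $[iy,3iy]$ and cuts $B(0,y)$ off from the target.

\subsection{Some a priori properties of the loops}

In this subsection $\Omega$, $\phi$ and $R$ are as in Theorem~\ref{thm:main}.
The \emph{depth} of a point is $1-|\phi|$.

\begin{lemma}\label{lem:fat}
Let $s$ be small and $R\ge s^{-10}$. Outside an event of probability
$R^Ce^{-c/s}$ the following hold.
\begin{enumerate}
\item Every arc $\Gamma$ of a loop with $\diam\phi(\Gamma)\ge s$ has a point
$v$ such that $B(\phi(v),cs^3)$ misses the unbounded component of
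$\C\setminus\phi(\Gamma)$.
\item Every point of $\overline\disc$ is within distance $s$ of a loop of
$\phi(\Theta)$ of diameter at most $s$. The same holds for $\partial\disc$ and
$\phi(\Theta_\partial)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut $\partial\disc$ into arcs of length about $s/10$. Each carries $c/s$
disjoint half-annuli with radii $2s^2$ and $4s^2$. Except with probability
$Cs^{-1}e^{-c/s}$, each arc has one that is crossed by a black bridge. No loop
crosses these bridges. This gives the second part of (2). It also shows that
every $\Gamma$ as in (1) reaches depth $s^2$. The first part of (2) follows from
finite energy, by looking for loops that surround a single face.

Fix an edge that starts at a vertex $o$ of depth at least $s^2/2$. There are at
most $R^C$ such edges. Put $m=c_1s^3/|\phi'(o)|$, where $c_1$ is so small that
$|\phi'|$ varies by at most a factor $2$ on $B(o,2m/s)$. Every $\Gamma$ as in
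(1) contains a subarc that starts with such an edge and leaves $B(o,m/s)$.
Trace the loop from this edge, and stop it at its first visit $x$ to
$\partial B(o,km)$, where $1\le k<1/s$. We claim that with conditional
probability at least $\eta$ one of two things happens. Either the loop never
leaves $B(o,(k+1)m)$, or before leaving it the traced arc encloses a ball of
radius $cm$ around one of its own points. The claim and a union bound give (1).

Remove from $B(o,(k+1)m)$ the traced arc. Remove also the radius opposite to
$x$, from the circle to its first intersection with the arc. The outer
component $N$ of what remains is simply connected. Map it onto $\half$ so that
$x\mapsto0$ and the point at distance $m/2$ radially beyond $x$ goes to $i$.
The annulus $\{m/2<|\cdot-x|<m\}$ separates the segment between these points
from the part of $\partial N$ that is not on the arc. By extremal length, the
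arc therefore accounts for an interval $(-y,y)$, where $y$ is an absolute
constant. On this interval the colour changes at $0$ and at most once more, at
$o$.

If the second change lies in $(-y/2,y/2)$, confinement gives the first
alternative. Otherwise apply sweeping at the scales $y/40$ and $y/8$. The loop
meets $[iy/40,3iy/40]$ and then encloses the half-disc of radius $y/8$. Koebe's
theorem gives the second alternative.
\end{proof}

\begin{remark}\label{rem:shield}
At each vertex of an arc $\Gamma$, all edges not in $\Gamma$ lie in one
component of $\C\setminus\Gamma$. So a connected union of edges that contains
$\partial\Omega$ and no edge of $\Gamma$ cannot enter the ball in (1). In
particular, that ball is unexplored until the tracing of $\Gamma$ begins.
\end{remark}

\begin{lemma}\label{lem:touch}
Let $\eps<w$ be small and $R\ge\eps^{-10}$. Outside an event of probability
$Cw^{-1}(\eps/w)^\beta$ the following holds. Every loop that has its white side
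inside, and has points of depth at most $\eps$ and at least $w$, touches the
boundary.
\end{lemma}

\begin{proof}
We work in $\disc$ and may assume that $\eps/w$ is small. For $x$ in a
$(w/10)$-net of $\partial\disc$, let $Q=B(x,w)\cap\{|\zeta|<1-\eps\}$ and
$J=B(x,w/4)\cap\{|\zeta|=1-\eps\}$. For some $x$, a loop as in the statement
contains a \emph{crossing}, that is, an oriented arc in $Q$ from $J$ to
$\partial B(x,w)$.

Trace the arcs that enter $Q$ through $J$, from left to right, each until it
leaves $Q$. When a crossing is found, its white side faces right, and the
region to its right is unexplored. Consider the circular arcs about its
starting point that run from $\partial\disc$ to its right side. Grouping their
radii dyadically gives $c\log(w/\eps)$ disjoint rectangles of bounded extremal
length, whose ends are at distance at least $\eps/2$. Except with probability
$C(\eps/w)^\beta$, one of them contains a white bridge. If the loop has its
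white side inside, this bridge forces it to touch the boundary.

Similarly, with probability at least $\eta$ a bridge between the radii $w/3$
and $w/2$ about $x$ blocks all further crossings. So the expected number of
crossings is bounded, and we sum over $x$.
\end{proof}

\subsection{The conformal geometry of pockets}

Let $\gamma$ be a curve in a domain $D$.

\begin{lemma}\label{lem:radius}
If $\rad(D,z)\ge Ce^u$, then with probability at least $1-Ce^{-cu}$ the point
$z$ lies in a pocket $P$ with $\rad(P,z)\ge e^{-u}\rad(D,z)$.
\end{lemma}

\begin{proof}
Stop each time the conformal radius has dropped by another factor $100$. Seen
from $z$, one of the two arcs contains a half-circle. A fixed rectangle with
both ends on this half-circle encloses $B(0,1/4)$. With probability at least
$\eta$ it contains a bridge that the curve cannot cross. In that case the radius
drops by at most a further factor $4$.
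\end{proof}

Suppose that $z,w\in D_t$. Let $y_t$ and $y_t^\xi$ be the nearest-point
projections of the tip and of the target to the geodesic segment $[z,w]$ of
$D_t$. Put
\[
x_t=\min\big\{\de_{D_t}(y_t,z),\ \de_{D_t}(y_t,w),\ \de_{D_t}(y_t,y_t^\xi)\big\}.
\]
The next lemma says that a pocket is unlikely to have a long neck.

\begin{lemma}\label{lem:neck}
Let $u\ge1$, $d=\de_D(z,w)$ and $\rad(D,z)\ge e^{C(u+d)}$. Outside an event of
probability $Ce^{-cu}$, one of the following holds.
\begin{enumerate}
\item The points $z,w$ lie in the same pocket $P$, and $\de_P(z,w)\le d+u$.
\item They lie in different pockets, and at some time $t$ we have $z,w\in D_t$,
$\de_{D_t}(z,w)\le d+u$ and $x_t\ge cu$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $u$ is large. We divide the curve into steps. A step is
\emph{final} if it cuts $z$ and $w$ off from the target or ends the curve. No
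step will separate $z$ from $w$. By Lemma~\ref{lem:radius} we may stop if
$\rad(D_t,z)$ drops by a factor $e^u$, so the crossing estimates apply
throughout.

\smallskip\noindent\emph{Outer steps.} Suppose that $y_t$ is within distance
$5$ of $z$ or $w$. Use half-plane coordinates with the tip at $0$ and $y_t$ at
$i$. Then $[z,w]\subset\{|\zeta|\ge1\}$. Run the curve until it leaves
$B(0,1/2)$. The map $\zeta+1/(4\zeta)$ shows that the distance from $z$ to $w$
increases by at most $C$.

Use confinement if the target is in $B(0,1/4)$, and sweeping otherwise. With
probability at least $\eta$, the step is final or reduces the conformal radius
at $z$ or $w$ by a factor $1-\eta$. By Lemma~\ref{lem:radius}, for each fixed
$\eps>0$ the number of outer steps is at most $\eps u$, except with probability
$Ce^{-c(\eps)u}$.

\smallskip\noindent\emph{Inner steps.} Otherwise map $D_t$ onto the strip
$\{0<\imag\zeta<\pi\}$ with the tip at $0$ and the two points at
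$\pm p_\pm+i\pi/2$, where $p_\pm>5$. Then $x_t=\min\{p_-,p_+,|\real\xi|\}$. Run
the curve until it leaves the box $(-3,3)\times[0,\pi-1/K)$, where $K$ is a
large constant. The distance from $z$ to $w$ increases by at most $C(K)$. Call
the exit \emph{good} if it is through the top of the box, at distance at least
$1/2$ from $\xi$. We claim that after a non-final step the new value $x'$
satisfies
\begin{equation}\label{eq:drift}
x'\ge x_t-C_0,\qquad\text{and}\qquad
x'\ge x_t+c\log K-C_0\quad\text{after a good exit},
\end{equation}
with $c$ and $C_0$ independent of $K$.

Let $F$ map the new domain onto the strip, fixing $\pm\infty$ and sending the
new tip to $0$. Put $A_\pm=|F(\pm4)|$. The function $\imag(F(\zeta)-\zeta)$ is
bounded and harmonic on the half-strips $\pm\real\zeta>3$, and it vanishes on
their horizontal sides. Hence $F(\zeta)=\zeta\pm A_\pm+O(1)$ for
$\pm\real\zeta\ge4$. Moreover $F(z)$ and $F(w)$ are at bounded hyperbolic
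distance from the midline. Therefore
\[
x'\ge\min\{p_-+A_-,\ p_++A_+,\ |\real F(\xi)|\}-C .
\]
This gives the first inequality in \eqref{eq:drift}, which is trivial when
$|\real\xi|<4$.

After a good exit, take the circular arcs with radii between $2/K$ and $1/4$
about the point of the upper line above the tip. Follow them from the upper
line until they hit the curve. Those on the right separate the tip and
$-\infty$ from $4$ and $+\infty$. They also separate the tip from $\xi$, if
$\xi$ is on that side. Their extremal length is at most $C/\log K$. On the other
hand, consider the crosscuts of the strip that separate $0$ and $-\infty$ from
$+\infty$ and a boundary point of real part $A$. Their extremal length is at
least $c/(1+\max\{A,0\})$. The same applies on the left. Thus $A_\pm$ and
$|\real F(\xi)|$ are at least $c\log K-C$, and \eqref{eq:drift} follows.

With probability at least $\eta$, independent of $K$, an inner step is final or
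has a good exit. If $|\xi|<1/2$, this is confinement. Otherwise one of the
intervals $[1,2]+i\pi$ and $[-2,-1]+i\pi$ is at distance at least $1$ from
$\xi$. Join it to $(-1/2,0)$ by a black bridge and to $(0,1/2)$ by a white
bridge, in fixed disjoint rectangles. The curve must stay between the bridges
until it reaches the upper line, so the exit is good.

\smallskip\noindent\emph{Conclusion.} Choose $\theta>0$ small and then $K$
large, so that
\[
e^{\theta C_0}\big(1-\eta+\eta K^{-c\theta}\big)\le1-\eta/2 .
\]
Let $x(k)$ be the value of $x_t$ after $k$ steps, and $N_k$ the number of outer
steps among them. An outer step starts with $x_t\le5$. So, for a large constant
$A$, the process
\[
e^{-\theta x(k)}\,(1-\eta/2)^{-k}\,A^{-N_k}\,
\mathbf 1\{\text{none of the first $k$ steps is final}\}
\]
is a supermartingale. It starts from at most $1$.

Let $C_1$ bound the increase of the distance in one step. Stop after the first
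non-final step at which the distance is at least $d+u-C_1$. If there is no such
step, then (1) holds. Otherwise $k\ge u/C_1-1$. By optional stopping, the
probability that this occurs with $x(k)\le\eps u$ and $N_k\le\eps u$ is at most
$(1-\eta/2)^{u/C_1-1}(Ae^\theta)^{\eps u}$. For small $\eps$ this is at most
$Ce^{-cu}$. So we may assume that $x(k)>\eps u$.

In strip coordinates there are now $cu$ disjoint vertical rectangles on each
side of the tip, closer to it than $z$, $w$ and $\xi$. Except with probability
$Ce^{-cu}$, there is a black bridge in one on the left and a white bridge in one
on the right. The curve then reaches the upper line between them. This
separates $z$ from $w$, and (2) holds.
\end{proof}

\begin{lemma}\label{lem:freeze}
Let $\nu$ be small, $\de_\half(\psi(z),i)\le\log(1/\nu)$ and
$\rad(D,z)\ge\nu^{-C}$. Let $\sigma$ be the first time at which the tip and the
target, seen from $z$, are within distance $\nu$. Outside an event of
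probability $C\nu^\beta$ we have $\sigma\le\nu^{-6}$ and
$\imag g_\sigma(z)\ge\nu^C$. Moreover, seen from $z$ at time $\sigma$, the rest
of the curve stays within $\nu^{1/2}$ of the target.
\end{lemma}

\begin{proof}
Let $Y=\nu^{-3}$ and $w=\psi^{-1}(iY)$. Apply sweeping at all scales between
$1/\nu$ and $Y/300$. Except with probability $C\nu^\beta$, the curve separates
$z$ from $w$ before it leaves $B(0,Y/100)$. Until then $y_t^\xi$ is at bounded
distance from $w$.

Apply Lemma~\ref{lem:neck} with $u$ a large multiple of $\log(1/\nu)$. At the
time $t$ of alternative (2), both $y_t$ and $y_t^\xi$ are at distance at least
$cu-C$ from $z$. Seen from $z$, the tip and the target are then within
$Ce^{-cu}\le\nu$ of each other. So $\sigma\le t\le Y^2$. Also
$\imag g_t(z)\ge e^{-\de_{D_t}(z,w)}\imag g_t(w)\ge\nu^C$. The last assertion
follows from confinement and Lemma~\ref{lem:radius}.
\end{proof}

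We say that $z$ is \emph{frozen} from time $\sigma$ on. Indeed, suppose that a
curve in $\disc$ stays in $B(1,y)$. The uniformizing map of the component of
$0$, normalized at $0$, is then within $Cy$ of the identity on
$\overline\disc\setminus B(1,2y)$. So after time $\sigma$, the points seen from
$z$ outside $B(\xi,2\nu^{1/2})$ move by at most $C\nu^{1/2}$. The white arc
changes by a set of length at most $C\nu^{1/2}$.

\section{The martingale observable and the driving process}
\label{sec:observable}

\subsection{The observable}

The fermionic observable of a Dobrushin domain is a function $F$ that is
constant on each tile. We use the following facts from \cite[Section~2]{Ch}; see
also \cite{Sm,CS}. They require only the bounds on side lengths and angles.
\begin{enumerate}
\item The observables of the domains slit by the interface, evaluated at a fixed
point away from the boundary, form a martingale.
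\item The form $F\,\de z+i\overline F\,\de\cQ$ is closed. With a suitable
normalization of $F$, we have $\imag(F^2\de z)+|F|^2\de\cQ=\de H$. At the tiling
vertex inside each face, $H$ takes a value in $[0,1]$. This value is $0$ for the
faces along the white arc and $1$ for those along the black arc. Across an edge
$e$ it changes by at most $\P(e\subset\gamma)^2$.
\item Let $v$ be at a large distance $\rho$ from the boundary. On
$B(v,9\rho/10)$ we have $|F|\le C\rho^{-1/2}$ and
$|F(z)-F(w)|\le C\rho^{-1/2}((1+|z-w|)/\rho)^\beta$.
\end{enumerate}
Let $\hm$ be the harmonic measure of the black arc, and let $\Phi$ be
holomorphic with $\imag\Phi=\hm$.

\begin{lemma}\label{lem:obs}
If $\rho=\dist(v,\partial D)$ is large, then
$|F(v)^2-\Phi'(v)|\le C\rho^{-1-\beta}$.
\end{lemma}

\begin{proof}
Put $\tilde F(\zeta)=\sqrt\rho\,F(v+\rho\zeta)$. Split a segment or a square
into pieces of size $\sqrt\rho$. On each piece $F$ is nearly constant by (3),
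and the average slope of $\cQ$ is $O(\rho^{-c_0/2})$ by \eqref{eq:flat}. So the
terms with $\de\cQ$ in (2) contribute only $O(\rho^{-\beta})$ after rescaling.
In particular, $|\int\tilde F\,\bar\partial\chi|\le C\rho^{-\beta}\|\chi\|_{C^2}$
for test functions $\chi$ supported in $B(0,9/10)$.

Mollify $\tilde F$ at a scale that is a small power of $1/\rho$, and subtract
the Cauchy transform of the $\bar\partial$-derivative of the result. This gives
a holomorphic function $f$ on $B(0,3/4)$ with
\begin{equation}\label{eq:localhol}
\tilde F=f+O(\rho^{-\beta}),\qquad
H(v+\rho\zeta)=H(v)+\imag\int_0^\zeta f^2+O(\rho^{-\beta}).
\end{equation}
Hence $H$ has the mean value property on $\partial B(v,\rho/2)$, up to an error
$O(\rho^{-\beta})$.

Run a Brownian motion from $v$. Observe it each time it has moved by half of its
distance to the boundary at the previous observation. Stop when that distance is
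at most $\ell=\rho^{\beta'}$, where $\beta'>0$ is small, and call the position
$v^*$. The boundary is connected, so the expected time spent at distance
comparable to $y$ from it is $O(y^2)$. Thus each dyadic scale receives $O(1)$
observations in expectation. Summing the errors gives
\[
(H-\hm)(v)=\E(H-\hm)(v^*)+O(\ell^{-\beta}).
\]

Consider the points that can be joined to both arcs by paths in $D$ of diameter
at most $\sqrt\rho$. Seen from $v$, they lie within $C\rho^{-1/4}$ of $a$ or
$b$. So $v^*$ is such a point with probability $O(\rho^{-1/4})$. Otherwise
suppose, by symmetry, that the boundary point nearest to $v^*$ is white. Then
$\hm(v^*)\le C(\ell/\sqrt\rho)^{1/2}$.

The segment from $v^*$ to that boundary point crosses $O(\ell)$ edges. If the
interface uses one of them, an open path of diameter at least $\sqrt\rho/2$
joins it to the black arc. By monotonicity and the annulus crossing bound
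\cite[Theorem~1.1]{CW}, this has probability $O(\rho^{-\beta})$. Hence
$H(v^*)=O(\ell\rho^{-\beta}+1/\ell)$.

For small $\beta'$ we conclude that $H-\hm=O(\rho^{-\beta})$ at $v$, with a new
$\beta$. The same holds on $B(v,\rho/2)$. The lemma follows from
\eqref{eq:localhol} and the gradient estimate for harmonic functions.
\end{proof}

\subsection{The driving process}

Let $\kappa=16/3$ and let $B$ be a Brownian motion. For an interface put
$\hat U=\sqrt\kappa B$. For a branch, let $\hat X\ge0$ be the solution of
\[
\hat X_t=\tfrac43\hat A_t-\sqrt\kappa B_t,\qquad
\hat A_t=\int_0^t\frac{\de s}{\hat X_s},
\]
which is $\sqrt\kappa$ times a Bessel process of dimension $3/2$. Put
$\hat V=2\hat A$ and $\hat U=\hat V-\hat X$. This pair drives
SLE$(\kappa,\kappa-6)$.

We need one deterministic fact about a branch. Use the coordinates $g_t$, and
suppose that the part traced after time $t$ reaches height $y$ for the first
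time. At that moment
\begin{equation}\label{eq:height}
X\ge cy .
\end{equation}
Indeed, the right side of this part, back to its last visit to the right arc,
belongs to the white arc. A Brownian motion from infinity hits it if it first
comes above the tip and then circles the tip clockwise at distance about $y/2$.

\begin{proposition}\label{prop:driving}
Let $\eps$ be small and $\rad(D,\psi^{-1}(i))\ge\eps^{-C}$. The curve can be
coupled with $B$ so that, with probability at least $1-\eps$,
\[
|U_t-\hat U_t|+|V_t-\hat V_t|\le\eps\qquad\text{for all }t\le1/\eps .
\]
For an interface the second term is omitted.
\end{proposition}

\begin{proof}
Put $\vartheta=\eps^{100}$ and $h=\vartheta^{100}$. Stop at the \emph{horizon},
the first time at which $t\ge1/\eps$, or $|U_t|\ge\eps^{-2}$, or, for a branch,
$|V_t|\ge\eps^{-2}$. Until then, by \eqref{eq:koebe}, the conformal radius of
$D_t$ at $g_t^{-1}(U_t+iy)$, $\vartheta\le y\le1$, is at least any prescribed
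power of $1/h$, provided that $C$ is large.

A branch alternates between \emph{dust periods}, which last until
$X\ge\vartheta$, and \emph{excursions}, which last until $X\le\vartheta^2$. An
interface is a single excursion.

\smallskip\noindent\emph{Increments in an excursion.} Divide the excursion into
steps. A step ends at the first vertex where the increments $u$ of $U$ and
$\tau$ of time satisfy $|u|\ge h$ or $\tau\ge h^2$. At the start of a step, let
$v=g_t^{-1}(U_t+i)$ and $q=1/X_t$. Put
\[
m_s=\Big(\frac{g_s'(v)}{g_s(v)-U_s}-\frac{g_s'(v)}{g_s(v)-V_s}\Big)^{1/2},
\]
with a continuous choice of the root. By Lemma~\ref{lem:obs}, the observable at
$v$ equals $\pm m_s/\sqrt\pi$ with relative error at most $h^3$. The sign does
not change during the step. Otherwise the martingale property would fail at some
vertex, because each possible turn has probability at least $c$ and $m$ barely
changes.

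The Loewner equation and Taylor's formula give, with $p=1/i$,
\[
\frac{\Delta m}{m}=\frac{p-q}2
\Big[u+q\Big(\frac{u^2}4-2\tau\Big)+p\Big(\frac{3u^2}4-4\tau\Big)\Big]
+O(h^3\vartheta^{-6}).
\]
Take conditional expectations, and then the real and imaginary parts of the
bracket. This gives
\begin{equation}\label{eq:moments}
\E[u^2-\kappa\tau]=O(h^3\vartheta^{-8}),\qquad
\E[u-\tfrac23q\tau]=O(h^3\vartheta^{-8}).
\end{equation}
Since $u^2+\tau\ge h^2$, we get $\E\tau\ge ch^2$. So the expected number of steps
before the horizon, in all excursions together, is at most $C/(\eps h^2)$.

\smallskip\noindent\emph{The dust.} In a step
$\Delta X=2q\tau-u+O(h^3\vartheta^{-4})$. By \eqref{eq:moments}, $\sqrt X$ is a
martingale during an excursion, up to a total bias much smaller than
$\vartheta$. It starts from at least $\sqrt\vartheta$ and stays below $2/\eps$.
Hence each excursion lasts until the horizon with conditional probability at
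least $c\eps\sqrt\vartheta$. Except with probability $\vartheta$, there are
therefore at most $\vartheta^{-3/5}$ excursions.

Divide each dust period into moves. A move ends when the curve leaves
$B(U_t,C\vartheta)$, in the coordinates at its start, or when the period ends. By
sweeping and \eqref{eq:height}, each move ends the period with probability at
least $\eta$. So, except with probability $2\vartheta$, there are at most
$\vartheta^{-2/3}$ moves in all. A move changes $U$ and $V$ by $O(\vartheta)$ and
takes time $O(\vartheta^2)$. The dust thus contributes $O(\vartheta^{1/3})$ to $U$
and $V$, and it lasts $O(\vartheta^{4/3})$ in total.

\smallskip\noindent\emph{The embedding.} Centre the variables $u-\frac23q\tau$ of
all the steps. Embed the resulting martingale in $\sqrt\kappa B$ by Skorokhod's
theorem. The increments of the embedding times have conditional mean
$\E\tau+O(h^3\vartheta^{-8})$ and second moment $O(h^4)$. By Doob's inequality,
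except with probability $\vartheta$, the embedding times stay within
$\vartheta^{10}$ of the time spent in excursions. The accumulated biases are also
at most $\vartheta^{10}$.

Let $A_t$ be the integral of $1/X_s$ over the excursion times up to $t$. Using the
modulus of continuity of $B$, we obtain with probability at least $1-\eps/2$ that
\[
U_t=\tfrac23A_t+\sqrt\kappa B_t+O(\vartheta^{1/3}),\qquad
V_t=2A_t+O(\vartheta^{1/3})
\]
up to the horizon. For an interface $A=0$, and this is the required
approximation.

For a branch put $Y=\frac43(A-\hat A)$, so that $X-\hat X=Y+O(\vartheta^{1/3})$.
While $Y\ge\vartheta^{1/4}$ we have $X\ge\hat X$, and $Y$ does not increase. While
$Y\le-2\vartheta^{1/4}$ we have $\hat X\ge X+\vartheta^{1/4}$. Then $Y$ does not
decrease during excursions, and during dust it decreases at rate
$O(\vartheta^{-1/4})$. Hence $|Y|\le3\vartheta^{1/4}$, which gives the
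approximation of $U$ and $V$.

Finally, except with probability $\eps/2$, the limiting processes stay below
$\eps^{-2}/2$ until time $1/\eps$. The horizon then occurs at time $1/\eps$.
\end{proof}

\section{Coupling of one generation}\label{sec:coupling}

We now consider two domains $D$ and $D'$, possibly on different $c_0$-regular
lattices. They carry marked points $z_1,\dots,z_n$ and $z_1',\dots,z_n'$. We
assume that a conformal map $D\to D'$ sends $z_j$ to $z'_j$, $a$ to $a'$ and $\xi$
to $\xi'$. Either both domains are Dobrushin and the curves are their interfaces,
or both are monochromatic of the same colour and the curves are branches. We say
that the pair is \emph{$\nu$-controlled} if all $z_j$ are within hyperbolic
distance $\log(1/\nu)$ of one point of the geodesic from $a$ to $\xi$. We choose
$\psi$ and $\psi'$ so that this point and its image go to $i$.

\subsection{Coupling of two curves}

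Two partial explorations are \emph{$\nu$-close at $j$} if, seen from $z_j$ and
$z_j'$ and suitably rotated, they satisfy two conditions. The white arcs differ
by a set of length at most $\nu$. And whenever one of $z_k,z_k'$ is seen at
distance at least $2\nu$ from the circle, the other is seen within distance $\nu$
of it.

\begin{lemma}\label{lem:curves}
Let $\nu$ be small. Suppose that the pair is $\nu$-controlled and that the
conformal radii at all marked points are at least $\nu^{-C}$. The curves can be
coupled so that, outside an event of probability $Cn\nu^\beta$, they are
$\nu$-close at every $j$ at every capacity time $t\in[0,\infty]$.
\end{lemma}

\begin{proof}
Couple both curves to the same Brownian motion by
Proposition~\ref{prop:driving}. Then $|U-U'|+|V-V'|\le\eps$ up to time
$T=\nu^{-18}$, where $\eps$ is a power of $\nu$ that we may take as high as we
wish. Apply Lemma~\ref{lem:freeze} at each marked point, with $\nu^3$ for the
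first curve and $2\nu^3$ for the second. Let $\sigma_j\le T$ be the freezing times
for the first curve.

The Loewner equation and Gr\"onwall's inequality give
\[
|g_t(z_k)-g'_t(z'_k)|\le
\frac{\eps\,\imag\psi(z_k)}{\sqrt{\imag g_t(z_k)\,\imag g'_t(z'_k)}},
\]
where here $g'_t$ denotes the maps of the second curve. For $t\le\sigma_j$ we have
$\imag g_t(z_j)\ge\nu^C$. A bound of the same form holds for every point seen from
$z_j$ at distance at least $\nu$ from the circle. If $\eps$ is a high enough power
of $\nu$, the explorations are therefore $\nu^4$-close on these points, and on the
white arcs, up to time $\sigma_j$. In particular, $z_j'$ is also frozen by time
$\sigma_j$. After that, both pictures change by $O(\nu^{3/2})$.
\end{proof}

\subsection{Pairing the loops}

Let $\delta_{jk}$ be the hyperbolic distance from $z_j$ to $z_k$ in the complement
of the explored set, truncated at $1$. It equals $1$ if the points are separated.
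Define $\delta_{jk}'$ in the same way.

An arc of a loop is \emph{$\lambda$-invisible} if no $\delta_{jk}$ changes by more
than $\lambda$ while it is traced. Two arcs, one in each model, are
\emph{$\lambda$-synchronous} if they have a common parametrization along which
$|\delta_{jk}-\delta'_{jk}|\le\lambda$. Here $j,k$ range over the marked points of
the corresponding domains in which the arcs are traced.

\begin{proposition}\label{prop:generation}
Let $\lambda$ be small and $n\le1/\lambda$. Let $D,D'$ be a $\lambda$-controlled
monochromatic pair, with conformal radii at least $\lambda^{-C}$ at all marked
points. Their generations can be coupled so that the following holds outside an
event of probability $\lambda$. Either a pocket of one of the curves contains two
marked points at distance more than $\log(1/\lambda)$, or both statements below
are true.
\begin{enumerate}
\item The remaining components partition the marked points in the same way in both
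models, and corresponding components have the same colour. They are conformally
equivalent together with their marked points, after each $z_j'$ has been moved
twice by a hyperbolic distance at most $\lambda$. The first move takes place after
the branch and the second at the end.
\item Some of the traced loops of the two models are paired. An unpaired loop
consists of at most two $\lambda$-invisible arcs. Two paired loops consist of four
corresponding arcs, some possibly empty. Corresponding arcs are either both
$\lambda$-invisible or $\lambda$-synchronous.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\nu$ be a high power of $\lambda$. All exceptional events below then have
total probability less than $\lambda$. We assume that no pocket contains marked
points at distance more than $\log(1/\lambda)$. By Lemma~\ref{lem:radius} we may
also assume that the conformal radii remain large enough.

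\smallskip\noindent\emph{The components.} Couple the branches by
Lemma~\ref{lem:curves}. Marked points in the same pocket are seen from one another
at distance at least $\lambda$ from the circle. So the two branches partition the
marked points in the same way. Let $P,P'$ be corresponding pockets, and let $z_j$
be the first marked point of $P$.

Call the pair $P,P'$ \emph{balanced} if both colours have length at least
$\nu^{1/4}$ in $P$, seen from $z_j$. Then both pockets are Dobrushin, and a
M\"obius map within $C\nu^{3/4}$ of the identity matches their white arcs. This
gives a conformal map $P\to P'$ that respects the arcs. We move each $z_k'$ to the
image of $z_k$, a hyperbolic distance of at most $C\nu^{3/4}/\lambda$. The new pair
is $\nu$-controlled, and we couple its interfaces by Lemma~\ref{lem:curves}. They
are $\lambda$-synchronous. Their pockets correspond as before, and a second move
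makes them conformally equivalent.

If the pair is not balanced, the same colour has length at most $2\nu^{1/4}$ in
both pockets. Trace their interfaces, if there are any, independently. By
confinement they stay in a set of diameter $C\nu^{1/8}$, seen from $z_j$ or $z_j'$.
So they are $\lambda$-invisible. The marked points remain together in a component
of the other colour, and one move makes the two components equivalent. Interfaces
in pockets without marked points are also invisible. This proves (1).

\smallskip\noindent\emph{The loops.} We return to the coupling of the branches and
use the notation of the proof of Lemma~\ref{lem:curves}. Let $y_0=\nu^C$ be a lower
bound for the heights of $z_j$ and $z_j'$ up to time $\sigma_j$. Put $\mu=\nu y_0$.
The \emph{span} of a loop is the time interval during which the branch follows it.
The process $X$ is positive inside spans and vanishes between them.

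We may assume the following for both branches, up to time $T$.
\begin{itemize}
\item[$(*)$] Within one span, $X$ does not pass from $[\mu/2,\infty)$ to
$[0,\eps]$ and back to $[\mu/2,\infty)$.
\end{itemize}
Indeed, $X$ is close to a Bessel process. So, except with negligible probability,
it makes at most $T\mu^{-3}$ descents from $\mu/2$ to $\eps$. After a descent, look
for a black bridge around the tip between the radii $2\eps$ and $c\mu$. Such a
bridge ends the span before $X$ returns to $\mu/2$. It is absent with probability
at most $C(\eps/\mu)^\beta$. Taking $\eps$ small enough gives $(*)$.

The \emph{core} of a loop of the first model is the smallest interval that contains
all times $t\le T$ of its span with $X_t\ge\mu$. On a nonempty core $X>\eps$ by
$(*)$, and so $X'>0$. The core therefore lies in the span of one loop of the second
model, and we pair these two loops. Between two cores $X$ vanishes and $X'\le\eps$.
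By $(*)$ for $X'$, different cores lie in different spans of the second model. On a
core the two arcs are $\lambda$-synchronous.

Outside the cores $X,X'\le2\mu$ up to time $T$. By \eqref{eq:height}, the part of a
branch traced during such an interval has height $O(\mu)$. If the interval starts
before $\sigma_j$, the distances $\delta_{jk}$ change by $O(\mu/y_0)=O(\nu)$. After
$\sigma_j$, and in particular after $T$, the points $z_j$ and $z_j'$ are frozen. So
the parts of a span before and after its core are $\lambda$-invisible. The same is
true of the whole span of an unpaired loop.

It remains to check that balanced pockets $P,P'$ belong to paired loops. The points
$z_j,z_j'$ are frozen from time $\sigma_j$ on. So most of the white arc of $P$ is
already present at that time, and $P$ belongs to the loop followed at time
$\sigma_j$. The same holds for $P'$. Moreover $X_{\sigma_j}\ge c\nu^{1/4}y_0\ge\mu$,
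so $\sigma_j$ lies in a core, and the two loops are paired.

The four arcs in (2) are the three parts of the span and the completing interface.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Comparison of two discrete models}

\begin{proposition}\label{prop:two}
There is a constant $K$ such that the following holds for small $s$. Let
$(\Omega,\phi)$ and $(\Omega',\phi')$ be as in Theorem~\ref{thm:main}, possibly on
different lattices, with radii in $[s^{-K},s^{-2K}]$. The two models can be coupled
so that the following has probability at least $1-s$. Every loop of diameter at
least $10s$ in one of $\phi(\Theta)$, $\phi'(\Theta')$ is within distance $10s$ of a
loop of the other, with the same colour inside.
\end{proposition}

\begin{proof}
Put $r=s^4$ and $L=\log(1/r)$. In both domains mark the preimages of the points of
$r\Z^2\cap B(0,1-r)$. There are $n\le4r^{-2}$ of them, at mutual hyperbolic
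distances at most $3L$. We will choose constants $K_1,K_2,K_3,K$, in this order. Put
$G=\lceil K_1L\rceil$ and $\lambda=r^{K_3}$.

\smallskip\noindent\emph{The construction.} We run $G$ rounds. At the start of a
round, the components that contain marked points form conformally equivalent
monochromatic pairs $D,D'$. Give $z_j\in D$ the weight
$\omega_j=\rad(\phi(D),\phi(z_j))\le1$. Choose $\xi$ so that neither it nor its image
is a vertex. Then choose $a$ so that each closed side of the geodesic from $a$ to
$\xi$ carries at least half of the weight in $D$.

Couple the generations in each pair by Proposition~\ref{prop:generation},
independently for different pairs, and move the points $z_j'$ accordingly. We stop
if the coupling fails. At the end we sample the unexplored components. By the Markov
property, both configurations have the correct law.

\smallskip\noindent\emph{The weights decay.} Let $z_j,z_k$ lie on opposite closed
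sides of the geodesic. We claim that, with probability at least $\eta$, the branch
separates them or reduces one of their weights by a factor $1-\eta$. Suppose first
that one of $\psi(z_j),\psi(z_k)$ has argument in $[\pi/4,3\pi/4]$. Sweeping at its
scale brings the curve within bounded hyperbolic distance of it, which reduces its
weight. Otherwise enclose the left point by a black bridge with both ends on the
negative half-axis. Enclose the right point by a white bridge with both ends on the
positive half-axis. The branch passes between these bridges and separates the points.

Consider
\[
\Psi=\sum_D\Big(\sum_{z_j\in D}\omega_j\Big)^2,
\]
set to $0$ if the construction has been stopped. Pairs on opposite sides account for
at least a quarter of $\Psi$, and no term increases. So each round multiplies $\E\Psi$
by at most $1-c$. We fix $K_1$ so that $\E\Psi\le r^{10}$ after $G$ rounds. Except
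with probability $r^6$, all weights are then at most $r^2$, unless we stopped.

\smallskip\noindent\emph{The construction is unlikely to stop.} In each model a marked
point is affected by at most $2G$ curves. Follow the decrease of $\log\rad$ at each
marked point, and the increase of the distance between each two points for as long as
they are together. Stop also if one of these totals exceeds $K_2L$. Until then, for
large $K$, all crossing estimates used above apply. Lemmas~\ref{lem:radius}
and~\ref{lem:neck} apply as well, for all $u\le2K_2L$.

Thus each increment $Z$, truncated at $2K_2L$, satisfies $\E e^{cZ}\le C$ conditionally
on the past. The moves contribute only $O(G\lambda)$. A given total therefore exceeds
$K_2L$ with probability at most $C^{2G}e^{-cK_2L}$. We fix $K_2$ so that this is at
most $r^{10}$, and we sum over all points and pairs.

Now take $K_3=2K_2+20$. The chosen geodesic meets a segment between two marked points,
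so all pairs $D,D'$ are $\lambda$-controlled. No pocket contains marked points at
distance more than $\log(1/\lambda)$. For large $K$ the conformal radii are as large as
Proposition~\ref{prop:generation} requires. That proposition is used at most $nG$
times, so the construction stops with probability at most $r$. In total, each
$\phi'(z_j')$ moves by at most $CG\lambda\le r^2$.

\smallskip\noindent\emph{Recovering the loops.} Assume that Lemma~\ref{lem:fat} holds
in both models, and measure lengths in $\disc$. Let $\Gamma$ be an arc of a loop of
diameter at least $s$, in either model. Let $v$ be the point given by that lemma. Take
the marked point $z_j$ nearest to $v$ and a grid neighbour $z_k$. By
Remark~\ref{rem:shield}, $\delta_{jk}\le Cs$ before $\Gamma$ is traced. By
\eqref{eq:koebe}, $\delta_{jk}\ge1/5$ afterwards. This has three consequences.

First, every loop of diameter at least $s$ is traced. Indeed, at the end all weights
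are at most $r^2$, so $\delta_{jk}\ge1/5$ for all grid neighbours. By conformal
equivalence the same holds in the second model.

Second, every $\lambda$-invisible arc has diameter less than $s$. So an unpaired loop
has diameter less than $2s$.

Third, consider two $\lambda$-synchronous arcs, and a parameter interval on which one of
them has diameter at least $s$. On this interval the corresponding $\delta_{jk}$ of the
other model rises from $O(s)$ to at least $1/6$. There, the distance from the marked
point to the explored set falls from more than $100r$ to less than $20r$. So on this
interval the two arcs come within distance $25r$ of each other. Now grow an interval
around any parameter value until the larger of the two diameters equals $s$. We find
that either both whole arcs have diameter less than $s$, or they are within distance
$3s$ at all equal times.

A loop of diameter at least $10s$ is therefore traced and paired. Of its four arcs, at
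least one is within distance $3s$ of its counterpart. Each other arc either has the same
property, or it and its counterpart have diameter less than $s$. Hence the two loops are
within distance $9s$. They touch the boundaries of domains of the same colour, so they
have the same colour inside.
\end{proof}

\subsection{Passing to the limit}

Take the coupling of Proposition~\ref{prop:two}. Loops of diameter less than $10s$ are
handled by Lemma~\ref{lem:fat}(2). Therefore
\begin{equation}\label{eq:full}
\LP\big(\phi(\Theta),\phi'(\Theta')\big)\le Cs .
\end{equation}

Next let $t=s^{\beta'}$ with $\beta'>0$ small. A boundary touching loop has its white
side inside. If its diameter is at least $2t$, its partner has diameter at least $t$, has
its white side inside, and has a point of depth at most $10s$. By Lemma~\ref{lem:fat}
applied with $t$, the partner also has a point of depth at least $ct^3$. By
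Lemma~\ref{lem:touch}, all such partners touch the boundary, except with probability
$Ct^{-3}(s/t^3)^\beta\le t$. Smaller boundary touching loops are again handled by
Lemma~\ref{lem:fat}(2). Hence
\begin{equation}\label{eq:boundary}
\LP\big(\phi(\Theta_\partial),\phi'(\Theta'_\partial)\big)\le Cs^{\beta'} .
\end{equation}
We take $s=\min\{R,R'\}^{-1/K}$. Then there is $\alpha>0$ such that both distances are at
most $CR^{-\alpha}$ whenever the two radii are large and within a factor $4$ of each
other.

Let $\Omega_k$ be admissible domains on the square lattice, which is $c_0$-regular after
decreasing $c_0$. We choose them so that $\partial\Omega_k$ is a Jordan curve at bounded
uniform distance from the circle $\partial B(0,2^k)$. Let $\phi_k:\Omega_k\to\disc$ be
normalized at the origin, and let $\Theta_k$ be the loops in $\Omega_k$. By
\cite[Theorem~1.1]{KS2}, $\phi_k(\Theta_k)$ converges in law to $\CLE$. By
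\cite[Theorem~1.1]{KS1}, the boundary touching loops converge in law to $\CLE_\partial$.

Two conventions in those articles differ from ours, and neither affects the limits. Their
loops and domains are rounded at the vertices. Also, \cite{KS1} counts every loop that runs
along a boundary face as touching. By Lemma~\ref{lem:touch}, this adds no macroscopic loops,
with probability tending to one.

Finally, let $(\Omega,\phi)$ be as in the theorem. We may assume that $R$ is large, and we
choose $k$ with $2^k\le R<2^{k+1}$. Compare $\Omega$ with $\Omega_k$, and $\Omega_j$ with
$\Omega_{j+1}$ for all $j\ge k$. By \eqref{eq:full} and the triangle inequality,
\[
\LP\big(\phi(\Theta),\CLE\big)\le CR^{-\alpha}+C\sum_{j\ge k}2^{-\alpha j}\le C'R^{-\alpha}.
\]
The same argument with \eqref{eq:boundary} gives the bound for the boundary touching loops.
This proves Theorem~\ref{thm:main}. \qed

\end{document}
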